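# Degree-independent stability of finite elements for elasticity in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a polynomial-preserving Bogovskiĭ operator on a simplex of any dimension. We deduce that the Scott–Vogelius pair is stable uniformly in the polynomial degree on every tetrahedral mesh, so that the $p$-version of the displacement method does not lock. We also prove that the Hu–Zhang stress element is uniformly $hp$-stable in every dimension. Finally, we construct exactly symmetric, conforming stress elements on curved tetrahedral meshes. They admit traction conditions, are uniformly $hp$-stable, and converge at the optimal rate in $h$ and $p$.

## 1. Introduction

Chen, Du and Hu [6] extend the Hu–Zhang element to curved plane domains. Like most stability proofs in elasticity, theirs inverts the divergence on polynomial bubbles and bounds the inverse by equivalence of norms. The constants therefore depend on the degree $p$ in an unknown way. Since curved elements are used in order to exploit high order, the underlying question is whether conforming methods remain stable as $p\to\infty$, in three dimensions and on curved meshes.

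### Previous results

*Displacement and Stokes elements.* On plane meshes, Vogelius [19] inverted the divergence on continuous piecewise polynomials with a bound growing algebraically in $p$. Ainsworth and Parker [1] obtained a uniform bound, and Parker and Süli [18] treated $L^r$ norms. In three dimensions, stability for each fixed degree is known on special meshes, including Alfeld splits [20, 11] and Freudenthal meshes ([21] for $p\ge6$, and [8, 15] for $p=4,5$). The stability constants of the discrete Bogovskiĭ operators in [13] are also allowed to depend on the degree.

*Symmetric stresses.* The Hu–Zhang element is stable in $\mathbb R^n$ for each fixed $p\ge n+1$ [14]. Aznaran, Hu and Parker [4] proved uniformity in $p$ for $n=2$.

*Curved meshes.* The analysis in [6] covers two dimensions, fixed degree and displacement boundary conditions. It loses half an order in the stress unless the degree is raised on boundary elements.

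I know of no degree-independent bound for the Scott–Vogelius or Hu–Zhang element in three dimensions, even on one tetrahedron.

### New results

We write $\|\cdot\|$ for the $L^2$ norm, $\|\cdot\|_k$ for the $H^k$ norm, and $L^2_0$ for the functions of mean zero. Constants hidden in $\lesssim$ never depend on the degree. Meshes are conforming simplicial meshes of bounded connected Lipschitz polytopes.

Let $T\subset\mathbb R^n$ be a simplex with vertices $a_i$ and barycentric coordinates $\lambda_i$, $0\le i\le n$. Put
$$V_p(T)=P_p^n\cap H_0^1(T)^n,$$
$$Q_p(T)=\{q\in P_{p-1}\cap L_0^2(T):\ q=0\text{ on }\{\lambda_i=\lambda_j=0\}\text{ for all }i\ne j\}.$$
The conditions defining $Q_p(T)$ are necessary for $q\in\operatorname{div}V_p(T)$.

**Theorem A.** For every $n\ge1$ there is a bounded linear operator $R:L_0^2(T)\to H_0^1(T)^n$ such that $\operatorname{div}Rq=q$ and $RQ_p(T)\subset V_p(T)$ for all $p$.

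For a tetrahedral mesh $\mathcal T$ of $\Omega$, let $V_p(\mathcal T)$ be the piecewise $P_p$ fields in $H_0^1(\Omega)^3$. Section 3 defines a finite number $\Lambda(\mathcal T)$ that depends only on the shapes of the vertex and edge stars.

**Theorem B.** For every tetrahedral mesh $\mathcal T$ there is a constant $C$ such that, for all $p$, each $q\in\operatorname{div}V_p(\mathcal T)$ has a preimage $v\in V_p(\mathcal T)$ with
$$\|v\|_1\le C\|q\|.$$
For $p\ge6$, $C$ depends only on $\Omega$, the shape regularity, and an upper bound for $\Lambda(\mathcal T)$.

Singular vertices and edges are allowed.

**Corollary C.**

1. On any fixed tetrahedral mesh, let $u_p\in V_p(\mathcal T)$ be the Galerkin approximation of $u\in H_0^1(\Omega)^3$ for the form $2\mu(\varepsilon(u),\varepsilon(v))+\lambda_L(\operatorname{div}u,\operatorname{div}v)$. Then $\|u-u_p\|_1\le C\inf_{v\in V_p(\mathcal T)}\|u-v\|_1$, with $C$ independent of $p$, $\mu>0$ and $\lambda_L\ge0$.
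2. The constant in Theorem B is independent of both $h$ and $p$ on Alfeld (barycentric) splits of shape-regular meshes for $p\ge3$, and on Freudenthal meshes of a cube for $p\ge4$.

The Hu–Zhang space $\Sigma_p^{HZ}$ is the sum of the continuous symmetric piecewise $P_p$ matrix fields and the symmetric piecewise $P_p$ fields whose normal trace vanishes on every element boundary.

**Theorem D.** Let $n\ge2$ and $p\ge n+1$. Every piecewise $P_{p-1}$ vector field $f$ equals $\operatorname{div}\tau$ for some $\tau\in\Sigma_p^{HZ}$ with $\|\tau\|_{H(\operatorname{div})}\le C\|f\|$. The constant depends only on the domain and the shape regularity.

The result for curved meshes is **Theorem E**, stated and proved in Section 5.

### Standard tools

Put $d=\min_i\lambda_i$. We use the following facts.

- **Hardy's inequality.** $\|v/d\|\lesssim\|v\|_1$ for $v\in H_0^1(T)$.
- **The regularized Poincaré operator** [7]. There is a bounded linear $\mathcal P:L^2(T)\to H^1(T)^n$ with $\operatorname{div}\mathcal Pq=q$ and $\mathcal PP_{p-1}\subset P_p^n$. It imposes no boundary condition.
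- **The Bernardi–Raugel operator** [5], built from Scott–Zhang interpolation and face bubbles. On a shape-regular tetrahedral mesh it maps $H^1$ fields linearly and boundedly to continuous piecewise cubics. It preserves the flux through every face, and zero values on a given union of boundary faces.

## 2. Proof of Theorem A

In this section we write $V_p=V_p(T)$ and $Q_p=Q_p(T)$. We prove the following statement by induction on $n$:

$(S_n)$ *Each $q\in Q_p$ has a preimage $v\in V_p$ with $\|v\|_1\lesssim\|q\|$.*

By the affine Piola transform, its validity does not depend on the choice of $T$. The plan is to localize $q$ to the vertices without raising the degree, solve on the cone at each vertex slice by slice, and then smooth. The remaining error is compact.

### 2.1. The range

The next lemma is known for $n=2,3$ [19, 17].

**Lemma 1.** $\operatorname{div}V_p=Q_p$, and $\bigcup_pQ_p$ is dense in $L_0^2(T)$.

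*Proof.* Let $B_\alpha=\lambda^\alpha/\alpha!$. Its integral depends only on $|\alpha|$. Hence $Q_p$ consists of the sums $\sum c_\alpha B_\alpha$ with $\sum c_\alpha=0$, taken over those $|\alpha|=p-1$ with at most one zero entry.

The space $V_p$ is spanned by the fields $B_\gamma(a_i-a_j)$, where $|\gamma|=p$ and all entries of $\gamma$ are positive. Their divergences are $B_{\gamma-e_i}-B_{\gamma-e_j}$. The sets $\{\gamma-e_i\}_i$ cover the admissible $\alpha$. The sets belonging to $\gamma$ and $\gamma-e_i+e_j$ overlap, and such moves connect all positive $\gamma$. So the divergences span $Q_p$.

Density holds because the polynomial multiples of $\lambda_0\cdots\lambda_n$ are dense in $L^2(T)$. ∎

### 2.2. One operator for all degrees

**Lemma 2.** $(S_n)$ implies Theorem A in dimension $n$.

*Proof.* We use Arveson's distance formula [3] in its block matrix form. Let $X_1\subset\dots\subset X_m$ and $Y_1\subset\dots\subset Y_m\subset Y$ be finite-dimensional Hilbert spaces, and let $A:X_m\to Y$ be linear. Then
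$$\min\{\|A-Z\|:\ ZX_k\subset Y_k\ \forall k\}=\max_k\|(I-\pi_{Y_k})A|_{X_k}\|,$$
where $\pi_{Y_k}$ is the orthogonal projection onto $Y_k$.

Take $X_k=Q_k$, $Y=V_m$ with the $H^1$ norm, and $Y_k=V_k\cap\ker\operatorname{div}$. By Lemma 1 there is a linear right inverse $A$ of the divergence with $AQ_k\subset V_k$ for $k\le m$. For $q\in Q_k$, the field $(I-\pi_{Y_k})Aq$ is the preimage of least norm in $V_k$. So $(S_n)$ bounds the right side independently of $m$.

With a minimizing $Z$, the operators $R_m=A-Z$ are uniformly bounded right inverses, and $R_mQ_k\subset V_k$ for $k\le m$. A diagonal subsequence converges on every $Q_k$. Extend the limit by density. ∎

### 2.3. Localization without raising the degree

**Lemma 3.** Fix $N$. Every $q\in P_m$ with $m\ge N$ can be written as
$$q=\sum_{|\alpha|=N}\lambda^\alpha r_\alpha,\qquad r_\alpha\in P_{m-N},\qquad\int_T\lambda^\alpha r_\alpha^2\le C(n,N)\|q\|^2,$$
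where each $\lambda^\alpha r_\alpha$ vanishes on every subsimplex of $T$ on which $q$ vanishes.

*Proof.* For $r\in P_\ell$ with $\ell\ge1$, put
$$r_j=r+\ell^{-1}(a_j-x)\cdot\nabla r.$$
Euler's identity gives $r_j\in P_{\ell-1}$. With $\partial_{ij}=(a_i-a_j)\cdot\nabla$, we have
$$\sum_j\lambda_jr_j=r,\qquad\sum_j\lambda_jr_j^2=r^2+\ell^{-2}\sum_{i<j}\lambda_i\lambda_j(\partial_{ij}r)^2.$$
The Jacobi operator $r\mapsto-\lambda^{-\alpha}\sum_{i<j}\partial_{ij}(\lambda^\alpha\lambda_i\lambda_j\partial_{ij}r)$ is symmetric in $L^2(\lambda^\alpha dx)$. It has eigenvalue $k(k+n+|\alpha|)$ on the orthogonal polynomials of degree $k$ [9]. Therefore
$$\sum_j\int_T\lambda^\alpha\lambda_jr_j^2\le(2+n+|\alpha|)\int_T\lambda^\alpha r^2.$$

Suppose $\lambda^\alpha r$ vanishes on a subsimplex $f$. Either $\lambda^\alpha\lambda_j$ vanishes identically on $f$, or $a_j\in f$ and $r|_f=0$. In the second case $a_j-x$ is tangent to $f$, so $r_j|_f=0$. In both cases $\lambda^\alpha\lambda_jr_j$ vanishes on $f$.

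Apply this splitting $N$ times, starting from $q$, and collect terms. ∎

### 2.4. The problem on a cone

Put $d_j=\min_{i\ne j}\lambda_i$.

**Lemma 4.** Let $n\ge2$ and assume Theorem A in dimension $n-1$. Let $g\in P_m$ vanish on all faces of codimension two that contain $a_j$. Then there is $w\in P_{m+1}^n$, vanishing on all facets that contain $a_j$, such that
$$\operatorname{div}w=g,\qquad\|\lambda_j^2w/d_j\|\lesssim\|\lambda_j^2g\|.$$

*Proof.* We may take $j=0$, $a_0=0$ and $\lambda_i=x_i$ for $i\ge1$. Put $s=\sum x_i=1-\lambda_0$. Write $x=s\theta$, with $\theta$ in the facet $\Theta=T\cap\{s=1\}$. Then $dx$ is a constant multiple of $s^{n-1}ds\,d\theta$. A bar denotes the mean over $\theta$.

*Removing the slice means.* Let
$$H(s)=\int_0^1t^{n-1}\bar g(ts)\,dt,\qquad\text{so that}\quad nH+sH'=\bar g.$$
Every monomial of $g$ contains at least $n-1$ different variables. Hence $s^{n-1}$ divides $H$, and
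$$w_1=c\,x_1\cdots x_n\,s^{1-n}H(s)\,e_1,\qquad c^{-1}=\overline{\theta_1\cdots\theta_n},$$
belongs to $P_{m+1}^n$. It vanishes on the coordinate hyperplanes, and $\overline{w_1\cdot\nabla s}=sH$. The divergence theorem gives
$$\overline{\operatorname{div}w_1}=s^{1-n}(s^nH)'=\bar g.$$
Pointwise, $|w_1|/d_0+|\operatorname{div}w_1|\lesssim|H|+|\bar g|$. Since $\lambda_0(x)\le\lambda_0(tx)$, Minkowski's inequality gives
$$\|\lambda_0^2H\|\le\int_0^1t^{n/2-1}dt\;\|\lambda_0^2\bar g\|,\qquad\|\lambda_0^2\bar g\|\le\|\lambda_0^2g\|.$$
Thus $w_1$ satisfies the required bound, and $\tilde g=g-\operatorname{div}w_1$ satisfies $\|\lambda_0^2\tilde g\|\lesssim\|\lambda_0^2g\|$.

*Solving on the slices.* The polynomial $\tilde g$ has zero slice means and vanishes on each subspace $\{x_i=x_l=0\}$, $i\ne l$. Its homogeneous part $g_k$ of degree $k$ inherits both properties. Hence $g_k|_\Theta\in Q_{k+1}(\Theta)$.

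Let $R$ be the operator of Theorem A on $\Theta$, with values tangent to $\Theta$. Define
$$w_2(s\theta)=s\,R[\tilde g(s\,\cdot)](\theta)=\sum_{k\le m}s^{k+1}(Rg_k)(\theta).$$
Since $Rg_k$ has degree at most $k+1$, the $k$th term is a homogeneous polynomial in $x$ of degree $k+1$. The field $w_2$ vanishes on the coordinate hyperplanes. It is tangent to the slices, so $\operatorname{div}w_2=\tilde g$. Hardy's inequality on $\Theta$ gives, for each $s$,
$$\int_\Theta|(w_2/d_0)(s\theta)|^2\,d\theta\lesssim\int_\Theta\tilde g(s\theta)^2\,d\theta.$$
Multiply by $(1-s)^4s^{n-1}$ and integrate. Then $w=w_1+w_2$ has all the stated properties. ∎

### 2.5. Smoothing that preserves traces and degrees

The next construction is modelled on the averaging operators used for polynomial trace liftings (Babuška–Suri, Muñoz-Sola) and on commuting smoothing by pullbacks (Schöberl, Christiansen–Winther).

**Lemma 5.** There are linear operators $E$ on polynomial vector fields and $E'$ on polynomials that do not raise the degree and satisfy
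$$\operatorname{div}Ez=E'\operatorname{div}z,\qquad Ez=z\ \text{ on }\partial T,$$
$$\|Ez\|_1\lesssim\min\{\|z\|_1,\|z/d\|\},\qquad\|E'r\|_1\lesssim\|r/d\|.$$

*Proof.* For $y=(y_0,\dots,y_n)\in T^{n+1}$, let $F_y(x)=\sum_i\lambda_i(x)y_i$ and $B_y=DF_y$. Then $F_y(T)\subset T$. Choose open balls $U_i\subset T$ so close to $a_i$ that $\det B_y\ge1/2$ whenever each $y_i\in U_i\cup\{a_i\}$. Choose signed functions $\rho_i\in C_c^\infty(U_i)$ with $\int\rho_i\ell=\ell(a_i)$ for all affine $\ell$. Define
$$\nu=\bigotimes_i\delta_{a_i}-\bigotimes_i(\delta_{a_i}-\rho_i\,dy_i),$$
$$Ez=\int\operatorname{adj}(B_y)\,z\circ F_y\,d\nu(y),\qquad E'r=\int\det(B_y)\,r\circ F_y\,d\nu(y).$$
These operators do not raise the degree, and the chain rule gives $\operatorname{div}E=E'\operatorname{div}$.

If $\lambda_i(x)=0$, then $F_y(x)$ does not depend on $y_i$. Moreover $\operatorname{adj}B_y$ is affine in $y_i$, because changing $y_i$ adds a matrix of the form $b\,\nabla\lambda_i^T$ to $B_y$. So $\delta_{a_i}-\rho_i\,dy_i$ annihilates the integrand, and $Ez(x)=z(x)$.

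Composition with $F_y$ is uniformly bounded on $L^2(T)$ and on $H^1(T)$. Hence $E$ and $E'$ are bounded in both norms.

For the weighted bound, expand $\nu$. This gives $E=\sum_{S\ne\emptyset}\pm E_S$, where in $E_S$ the variables $y_k$, $k\in S$, are integrated against $\rho_k$ and the others equal $a_k$. Fix an interior point $x$, and choose $i\in S$ with $\lambda_i(x)$ maximal over $S$. Then
$$(Dz)(F_yx)=\lambda_i(x)^{-1}D_{y_i}[z(F_yx)],$$
$$d(F_yx)\le\lambda_i(F_yx)\le\sum_{k\in S}\lambda_k(x)\le(n+1)\lambda_i(x).$$
Integration by parts in $y_i$ therefore gives
$$|\nabla E_Sz(x)|\lesssim\int_{\prod_{k\in S}U_k}|z/d|(F_yx)\,dy_S.$$
Minkowski's inequality yields $\|\nabla Ez\|\lesssim\|z/d\|$. The proof for $E'$ is identical. ∎

### 2.6. The induction

Statement $(S_1)$ follows by integration. Let $n\ge2$ and assume $(S_{n-1})$. By Lemma 2, Lemma 4 is available.

Put $N=3n+4$, and let $q\in Q_p$ with $p>N$. Split $q$ by Lemma 3. For each $|\alpha|=N$, choose $j=j(\alpha)$ with $\alpha_j\ge4$, and put
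$$g_\alpha=\lambda^{\alpha-4e_j}r_\alpha\in P_{p-5}.$$
This polynomial vanishes on the faces of codimension two that contain $a_j$. Also $\|\lambda_j^2g_\alpha\|^2\le\int\lambda^\alpha r_\alpha^2\lesssim\|q\|^2$.

Let $w_\alpha\in P_{p-4}^n$ be the field given by Lemma 4. Then
$$u=\sum_\alpha\lambda_j^4w_\alpha\in V_p,\qquad\operatorname{div}u=q+\xi,\qquad\xi=4\sum_\alpha\lambda_j^3\,w_\alpha\cdot\nabla\lambda_j.$$
Since $d\ge\lambda_jd_j$, we have $\|u/d\|+\|\xi/d\|\lesssim\|q\|$.

Now set
$$v=Eu+(I-E)\mathcal Pq,\qquad r=E'\xi.$$
By Lemma 5,
$$v\in V_p,\qquad\operatorname{div}v=q+r,\qquad\|v\|_1+\|r\|_1\le C_0\|q\|,\tag{1}$$
with $C_0$ independent of $p$. In particular $r\in Q_p$.

Let $\pi_k$ be the $L^2$ projection onto $Q_k$. By Lemma 1, $\pi_k\to I$ strongly on $L_0^2$, and hence uniformly on compact sets. By Rellich's theorem we can fix $k\ge N$ such that
$$\|\varphi-\pi_k\varphi\|\le(2C_0)^{-1}\|\varphi\|_1\qquad\text{for all }\varphi\in H^1\cap L_0^2.$$

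The finitely many degrees $p\le k$ are covered by Lemma 1. For $p>k$, choose $z\in V_k$ with $\operatorname{div}z=\pi_kr$ and $\|z\|_1\lesssim\|r\|$. Then (1) gives
$$\|v-z\|_1\lesssim\|q\|,\qquad\|q-\operatorname{div}(v-z)\|\le\tfrac12\|q\|.$$
The residual again lies in $Q_p$. Iterating and summing the geometric series proves $(S_n)$. Lemma 2 now gives Theorem A. ∎

## 3. Arbitrary tetrahedral meshes

Let $\lambda_a$ now denote the hat function of a vertex $a$. The stars $\omega_a$ and $\omega_e$ are the unions of the tetrahedra containing the vertex $a$ or the edge $e$. Define the following finite-dimensional spaces.

- For $k=1,2$, $\Psi_{a,k}$ consists of the continuous fields on $\omega_a$ that are piecewise homogeneous polynomials of degree $k$ in $x-a$ and vanish on the boundary faces containing $a$.
- $\Psi_e$ consists of the continuous piecewise affine fields on $\omega_e$ that vanish on $e$ and on the boundary faces containing $e$.

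Let $\Lambda(\mathcal T)$ be the least constant such that, for each of these spaces $\Psi$, every $g\in\operatorname{div}\Psi$ has a preimage $\psi\in\Psi$ with $\|\nabla\psi\|\le\Lambda\|g\|$. This number is finite. It is bounded on any family of meshes whose stars fall into finitely many similarity classes.

### 3.1. Extending an edge trace

**Lemma 6.** Let $K$ be a shape-regular tetrahedron of unit diameter with edge $e=[a,b]$. Put $\alpha=\lambda_a$, $\beta=\lambda_b$ and $s=1-\alpha-\beta$. Let $q\in P_m$, $m\ge4$, vanish together with its gradient at $a$ and $b$. Then there is a polynomial $H(\alpha,\beta)$ of degree at most $m$, divisible by $\alpha^2\beta^2$, such that
$$H=q\ \text{ on }e,\qquad\|H\|_K+\|s\nabla H\|_K\lesssim\|q\|_K.$$

*Proof.* By an affine map we may assume that $K$ is a reference tetrahedron. Fix $\rho\in C_c^\infty(\operatorname{int}K)$ with integral one, and put
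$$G(\alpha,\beta)=\int q(\alpha a+\beta b+sy)\rho(y)\,dy.$$
This polynomial has degree at most $m$ and equals $q$ when $s=0$. It vanishes with its gradient at $(1,0)$ and $(0,1)$.

Let $A(\alpha,\beta)$ be the mean of $|q|$ over the tetrahedron $\alpha a+\beta b+sK$. Integration by parts in $y$ gives $|\nabla^kG|\lesssim s^{-k}A(\alpha,\beta)$ for $k\le2$.

Since $s$ is invertible modulo the ideal $(\alpha^2,\beta^2)$, there is $\pi\in\operatorname{span}\{1,\alpha,\beta,\alpha\beta\}$ with $G-s^2\pi\in(\alpha^2,\beta^2)$. Its coefficients are $O(A(0,0))$. Replace $G$ by $G-s^2\pi$. The degree bound, the trace and the vanishing at the two corners are preserved, and
$$|\nabla^kG|\lesssim s^{-k}\big(A(\alpha,\beta)+A(0,0)\big),\qquad k\le2.\tag{2}$$

Put $r=1-\beta$, $g_0(\beta)=G(0,\beta)$ and $g_1(\beta)=\partial_\alpha G(0,\beta)$. Then $\beta^2r^2$ divides $g_0$ and $\beta^2r$ divides $g_1$. Hence
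$$G_a=g_0\,(1-\alpha^2/r^2)+g_1\,\alpha(1-\alpha/r)$$
is a polynomial of degree at most $m$. It is divisible by $\beta^2$ and vanishes when $s=0$. Moreover $G-G_a$ is divisible by $\alpha^2$.

Define $G_b$ by exchanging the roles of $\alpha$ and $\beta$. Then $H=G-G_a-G_b$ has the required degree, trace and divisibility.

Since $\alpha,s\le r$, estimate (2) at the point $(0,\beta)$ gives
$$|G_a|+s|\nabla G_a|\lesssim A(0,\beta)+A(0,0),$$
and similarly for $G_b$. A point $x\in K$ with coordinates $(\alpha,\beta)$ lies in each of the four tetrahedra defining $A(\alpha,\beta)$, $A(0,\beta)$, $A(\alpha,0)$ and $A(0,0)$. All four are homothetic to $K$. So $|H|+s|\nabla H|$ is bounded by a constant times the Hardy–Littlewood maximal function of $q1_K$. The maximal theorem finishes the proof. ∎

### 3.2. Proof of Theorem B

On a fixed mesh the degrees $p\le5$ are covered by finite dimensionality, so let $p\ge6$. As in [19, 21], we remove means, vertex values and edge traces in turn. After each step we again call the residual $q$. It stays in $\operatorname{div}V_p(\mathcal T)$, so $q=\operatorname{div}u$ for some $u\in V_p(\mathcal T)$. No bound on $u$ is used. Local estimates are written on stars scaled to unit diameter.

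**Step 1: means.** Solve the continuous divergence equation in $H_0^1(\Omega)^3$ and apply the Bernardi–Raugel operator. After subtracting the divergence of the result, $q$ has mean zero on every element.

**Step 2: vertices.** Fix a vertex $a$. Let $q_0$ and $q_1$ be the piecewise homogeneous Taylor terms of $q$ at $a$ of degrees $0$ and $1$. The Taylor term of $u$ of degree $k$ lies in $\Psi_{a,k}$, so $q_{k-1}\in\operatorname{div}\Psi_{a,k}$.

The inverse inequalities on a tetrahedron give $\|q\|_\infty\lesssim p^3\|q\|$ and $\|\nabla q\|_\infty\lesssim p^5\|q\|$. With $s=1-\lambda_a$, we can therefore choose $\psi_k\in\Psi_{a,k}$ such that
$$\operatorname{div}\psi_k=q_{k-1},\qquad|\psi_k|+s|\nabla\psi_k|\lesssim p^{2k+1}s^k\|q\|_{\omega_a}\qquad(k=1,2).$$

Let $M=\lfloor p/6\rfloor$, let $T_M$ be the Chebyshev polynomial, and put
$$\kappa(s)=\frac{1-T_M(1-2s)}{2M^2s},\qquad\phi(s)=\big(1+(2M^2+1)s\big)(1-s)^3\kappa(s)^6.$$
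On $[0,1]$ we have $0\le\kappa\le\min\{1,(M^2s)^{-1}\}$ and $|s\kappa'|\le2$. Also $\kappa=1-\frac{M^2-1}{3}s+O(s^2)$. Consequently
$$\deg\phi\le p-2,\qquad\phi(0)=1,\qquad\phi'(0)=0,\qquad|\phi|+|s\phi'|\lesssim(1+p^2s)^{-4}.$$

The field $v_a=\phi(s)(\psi_1+\psi_2)$, extended by zero, lies in $V_p(\mathcal T)$. On each element of $\omega_a$, its divergence has the same value and gradient at $a$ as $q$. Because of the factor $\lambda_a^3$, that divergence vanishes with its gradient at all other vertices. Finally,
$$\|v_a\|_1^2\lesssim\|q\|_{\omega_a}^2\sum_{k=1}^2p^{4k+2}\int_0^1\frac{s^{2k}\,ds}{(1+p^2s)^8}\lesssim\|q\|_{\omega_a}^2.$$
Subtract $\sum_a\operatorname{div}v_a$. Now each $q|_K$ vanishes with its gradient at the vertices of $K$.

**Step 3: edges.** Fix $e=[a,b]$ and $x\in e$. We claim that the piecewise constant function $\sum_{K\supset e}q|_K(x)\,1_K$ belongs to $\operatorname{div}\Psi_e$.

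It is the divergence of the field equal to $y\mapsto D(u|_K)(x)(y-x)$ on each $K\supset e$. This field is continuous on $\omega_e$ and vanishes on the boundary faces containing $e$. If $e$ is a boundary edge, it lies in $\Psi_e$. Otherwise, subtract a globally affine divergence-free field that agrees with it on $e$. This proves the claim.

Let $L$ be the $L^2$ projection onto $\operatorname{div}\Psi_e$, followed by the right inverse of least seminorm. Put $\psi_K=L1_K$ and $s=1-\lambda_a-\lambda_b$. Then $|\psi_K|\lesssim s$ and $|\nabla\psi_K|\lesssim1$. Let $H_K$ be given by Lemma 6 for $q|_K$ with $m=p-1$, and define on $\omega_e$
$$v_e=\sum_{K\supset e}H_K(\lambda_a,\lambda_b)\,\psi_K.$$

Because of the factor $\lambda_a^2\lambda_b^2$, its extension by zero lies in $V_p(\mathcal T)$ and has zero gradient on all other edges. On $e$, its divergence is $\sum_KH_K\operatorname{div}\psi_K$. By the claim, this equals the trace of $q$ from each adjacent element. Lemma 6 gives $\|v_e\|_1\lesssim\|q\|_{\omega_e}$.

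Subtract $\sum_e\operatorname{div}v_e$. Now each $q|_K$ vanishes on the edges of $K$.

**Step 4: interiors.** By scaling and finite overlap, the field $w=\sum v_a+\sum v_e$ satisfies
$$\sum_K\big(h_K^{-2}\|w\|_K^2+\|\nabla w\|_K^2\big)\lesssim\|q^{\rm orig}\|^2,$$
where $q^{\rm orig}$ is the original datum.

For an interior face $F$, let $b_F$ be the product of its three hat functions and $n_F$ a unit normal. Subtract from $w$ the multiple of $b_F^2n_F\in V_6(\mathcal T)$ that cancels its flux through $F$. The trace inequality shows that the bound on $w$ is preserved. Since $\nabla(b_F^2)$ vanishes on all edges, the edge traces of the residual are unchanged, and its element means are zero again.

The residual now lies in $Q_p(K)$ for every $K$. Theorem A and the affine Piola transform remove it element by element. ∎

### 3.3. Proof of Corollary C

(1) Let $\pi$ be the $L^2$ projection onto $\operatorname{div}V_p(\mathcal T)$, and let $v_0$ be the best $H^1$ approximation of $u$. Apply Theorem B to $\pi\operatorname{div}(u-v_0)$ and add the result to $v_0$. This gives $v$ with $\operatorname{div}v=\pi\operatorname{div}u$ and $\|u-v\|_1\lesssim\|u-v_0\|_1$. For $w=u_p-v$, Galerkin orthogonality gives
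$$2\mu\|\varepsilon(w)\|^2+\lambda_L\|\operatorname{div}w\|^2=2\mu(\varepsilon(u-v),\varepsilon(w)).$$
Korn's inequality finishes the proof.

(2) Let $K^A$ be the Alfeld split of a tetrahedron $K$. By [11], $\operatorname{div}V_p(K^A)$ consists of all piecewise $P_{p-1}$ functions of mean zero. Apply Theorem B on one reference split, and then the Piola transform. For each such function $q$ we obtain
$$v\in V_p(K^A),\qquad\operatorname{div}v=q,\qquad\|\nabla v\|_K\lesssim\|q\|_K,\tag{3}$$
with a constant depending only on the shape regularity of $K$. Together with Step 1 on the unsplit mesh, this proves the Alfeld case.

Freudenthal meshes have finitely many star shapes, so Theorem B covers $p\ge6$. For the two degrees $p=4,5$, bounds independent of $h$ are proved in [8, 15]. ∎

## 4. Proof of Theorem D

Let $RM$ be the space of rigid motions. On a reference simplex $T$ we have
$$\|u\|\lesssim\|\varepsilon(u)\|_{-1}\lesssim\|d\,\varepsilon(u)\|\qquad\text{for }u\in H^1(T)^n,\ u\perp RM.\tag{4}$$
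The second inequality is dual to Hardy's. The first is Korn's inequality in $L^2$. To obtain it, apply Nečas's inequality [16],
$$\|v\|_{-k}\lesssim\|v\|_{-k-1}+\|\nabla v\|_{-k-1},$$
with $k=0,1$. Second derivatives of $u$ are combinations of first derivatives of $\varepsilon(u)$, so $\|u\|\lesssim\|u\|_{-1}+\|\varepsilon(u)\|_{-1}$. Compactness removes the first term on $RM^\perp$.

Put $t_{ij}=a_i-a_j$ and define
$$Su=\sum_{i<j}\lambda_i\lambda_j\,\big(t_{ij}^T\varepsilon(u)t_{ij}\big)\,t_{ij}t_{ij}^T.$$
For $u\in P_{p-1}^n$, this is a symmetric field of degree at most $p$. On each facet, either $\lambda_i\lambda_j=0$ or $t_{ij}$ is tangential. So $Su$ has zero normal trace.

The matrices $t_{ij}t_{ij}^T$ form a basis of the symmetric matrices, and $d^2\le\lambda_i\lambda_j\le1$. By (4), for $u\perp RM$,
$$\|u\|^2+\|Su\|^2\lesssim\sum_{i<j}\int_T\lambda_i\lambda_j\big(t_{ij}^T\varepsilon(u)t_{ij}\big)^2=(Su,\varepsilon(u)).\tag{5}$$

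Let $f\in P_{p-1}^n\cap RM^\perp$. By (5) there is $u$ in the same space with
$$(Su,\varepsilon(w))=-(f,w)\qquad\text{for all }w\in P_{p-1}^n.$$
Since $\operatorname{div}Su\in P_{p-1}^n$, integration by parts gives $\operatorname{div}Su=f$. Taking $w=u$ and using (5) gives $\|Su\|\lesssim\|f\|$.

For an element $K=BT+b$, use the transformations $\tau=B\hat\tau B^T$ and $f=B\hat f$. They preserve symmetry, zero normal trace, the divergence equation and orthogonality to $RM$. Thus every $f\in P_{p-1}^n$ orthogonal to $RM$ on $K$ is the divergence of a Hu–Zhang bubble $\tau_K$ with $\|\tau_K\|_K\lesssim h_K\|f\|_K$.

For general $f$, let $f_0$ be its elementwise $L^2$ projection onto $P_n^n$. Stability at the single degree $n+1$ [14] gives $\tau_0\in\Sigma_{n+1}^{HZ}$ with $\operatorname{div}\tau_0=f_0$ and $\|\tau_0\|\lesssim\|f_0\|$. The remainder $f-f_0$ is orthogonal to $RM$ on each element. Adding its bubbles to $\tau_0$ proves the theorem. ∎

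## 5. Symmetric stresses on curved tetrahedral meshes

The element of [6] is conforming because interior edges stay straight. In three dimensions, interior faces next to a curved boundary are generally curved too. We therefore use a different element: we symmetrize Piola-mapped Raviart–Thomas fields by local curls. Correcting asymmetry by a curl is a classical device, going back to Belinfante and Rosenfeld; see [2, 12] for finite element versions. Estimate (3) makes it a finite-dimensional construction with a degree-independent bound.

### 5.1. Setting and statement

Let $\hat{\mathcal T}$ be a shape-regular tetrahedral mesh of $\hat\Omega$. Split its boundary faces into $\hat\Gamma_D\ne\emptyset$ and $\hat\Gamma_N$. Let $\Phi$ be a bi-Lipschitz map from $\hat\Omega$ onto a Lipschitz domain $\Omega$. Assume that on each element $\hat K$ it is a polynomial of degree at most $m$ with
$$|D\Phi-I|\le\delta_0,\qquad h_{\hat K}|D^2\Phi|\le1.\tag{6}$$
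Standard isoparametric meshes satisfy (6) for small $h$. Write $K$, $\Gamma_D$, $\Gamma_N$ for the images under $\Phi$, and $J=\det D\Phi$.

Let $(\sigma,u)$ solve
$$\mathcal A\sigma=\varepsilon(u),\quad\operatorname{div}\sigma=-f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma_D,\qquad\sigma n=0\ \text{ on }\Gamma_N,$$
where $f\in L^2(\Omega)^3$ and $2\mu\mathcal A\sigma=\sigma-\frac{\lambda_L}{3\lambda_L+2\mu}(\operatorname{tr}\sigma)I$.

Matrix fields on $\Omega$ and $\hat\Omega$ are related by the row-wise Piola transform $\omega\circ\Phi=J^{-1}\hat\omega\,D\Phi^T$. Let $U_p$ consist of the vector fields $v$ for which $v\circ\Phi$ is piecewise $P_p$.

**Theorem E.** There is $\delta_0\in(0,\frac12]$ such that the following holds for all $p\ge2$ and $m\ge1$. The space $\Sigma_p^\Phi$ constructed below consists of symmetric $H(\operatorname{div})$ fields with zero traction on $\Gamma_N$, and:

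1. If $\tau\in\Sigma_p^\Phi$ and $\operatorname{div}\tau\perp U_p$, then $\operatorname{div}\tau=0$.
2. For all $v\in U_p$, $\ \sup_{0\ne\tau\in\Sigma_p^\Phi}(\operatorname{div}\tau,v)/\|\tau\|_{H(\operatorname{div})}\ge c\|v\|$.
3. There is a unique $(\sigma_h,u_h)\in\Sigma_p^\Phi\times U_p$ such that, for all $(\tau,v)\in\Sigma_p^\Phi\times U_p$,
$$(\mathcal A\sigma_h,\tau)+(\operatorname{div}\tau,u_h)=0,\qquad(\operatorname{div}\sigma_h,v)=-(f,v).$$
If $\hat\sigma$ is elementwise in $H^t$ with $t\ge1$, then
$$\|\sigma-\sigma_h\|\le C_t\,\frac{h^{\min\{t,p+1\}}}{p^t}\,\|\hat\sigma\|_{H^t(\hat{\mathcal T})}.$$

The constants $\delta_0$, $c$ and $C_t$ are independent of $h,p,m,\mu,\lambda_L$. They depend on the shape regularity. They depend on the two domains only through their diameters and the norms of the continuous right inverses of the divergence with the relevant boundary conditions.

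### 5.2. The space

Let $W_p$ consist of the fields $\omega$ such that the rows of $\hat\omega$ are $H(\operatorname{div})$-conforming, lie elementwise in $P_p^3+xP_p$, and have zero normal trace on $\hat\Gamma_N$. Let $W_p^0$ be the subspace on which $\int_K(\omega-\omega^T)=0$ for every $K$.

For vector fields $z_{ij}=-z_{ji}$ with components $z_{ijl}$, put
$$(\mathcal Dz)_{ij}=\tfrac12\sum_l\partial_l\,(z_{ijl}-z_{ilj}-z_{jli}).$$
The bracket is antisymmetric in $j,l$, so each row of $\mathcal Dz$ is a curl. Direct subtraction gives
$$(\mathcal Dz)_{ij}-(\mathcal Dz)_{ji}=\operatorname{div}z_{ij}.\tag{7}$$

Let $\omega\in W_p^0$. On each $\hat K$, the matrix
$$J\,(\omega-\omega^T)\circ\Phi=\hat\omega\,D\Phi^T-D\Phi\,\hat\omega^T\tag{8}$$
is a polynomial of degree at most $p+m$ with mean zero. Let $\hat z_{ij}\in V_{p+m+1}(\hat K^A)$ be the field of least $H^1$ seminorm whose divergence is the $(i,j)$ entry of (8). Let $z_{ij}\in H_0^1(K)^3$ be its Piola transform, and put
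$$\mathcal S\omega=\omega-\mathcal Dz.$$
By (7), $\mathcal S\omega$ is symmetric. It has the same divergence and normal traces as $\omega$. By (3), (6) and Friedrichs' inequality,
$$\|\mathcal S\omega-\omega\|\lesssim\|\omega-\omega^T\|.\tag{9}$$

Define $\Sigma_p^\Phi=\mathcal SW_p^0$. If $\Gamma_N=\emptyset$, add the constant multiples of $I$ to this space.

**Lemma 7.** For every $\omega\in W_p$ there is $\tau\in\Sigma_p^\Phi$ with $\operatorname{div}\tau=\operatorname{div}\omega$ and $\|\tau-\omega\|\lesssim\|\omega-\omega^T\|$.

*Proof.* Let $\mathcal M\omega$ be the elementwise mean of the matrix (8). Then $W_p^0=\ker\mathcal M$ and $\|\mathcal M\omega\|\lesssim\|\omega-\omega^T\|$.

Let $k$ be a piecewise constant skew matrix field on $\hat{\mathcal T}$. Since $\hat\Gamma_D\ne\emptyset$, each $k_{ij}$ is the divergence of an $H^1$ field vanishing on $\hat\Gamma_N$. The Bernardi–Raugel operator turns these into continuous piecewise cubics $\hat y_{ij}=-\hat y_{ji}$. They depend linearly on $k$, vanish on $\hat\Gamma_N$ and satisfy $\|\hat y\|_1\lesssim\|k\|$. The element means of $\operatorname{div}\hat y_{ij}$ equal $k_{ij}$.

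Let $\eta(k)$ be the Piola transform of $\mathcal D\hat y$. It is divergence-free, lies in $W_2$, and satisfies $\|\eta(k)\|\lesssim\|k\|$. By (6) and (7),
$$\|\mathcal M\eta(k)-k\|\le C\delta_0\|k\|.$$
Fix $\delta_0$ with $C\delta_0\le1/2$. Then there is $k$ with $\mathcal M\eta(k)=\mathcal M\omega$ and $\|k\|\le2\|\mathcal M\omega\|$. Take $\tau=\mathcal S(\omega-\eta(k))$ and use (9). ∎

### 5.3. Proof of Theorem E

We use the $hp$ approximation theorem of Ern, Gudi, Smears and Vohralík [10], applied to each row. Let $\hat\zeta\in H(\operatorname{div})$ have zero normal trace on $\hat\Gamma_N$ and be elementwise in $H^t$, $t\ge1$. Then there is $\omega\in W_p$ such that $\operatorname{div}\hat\omega$ is the elementwise $L^2$ projection of $\operatorname{div}\hat\zeta$ onto $P_p^3$, and
$$\|\hat\zeta-\hat\omega\|\le C_t\,h^{\min\{t,p+1\}}p^{-t}\|\hat\zeta\|_{H^t(\hat{\mathcal T})}.\tag{10}$$

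(1) Each $\tau\in\Sigma_p^\Phi$ has the same divergence as some $\omega\in W_p$. Moreover,
$$(\operatorname{div}\omega,v)_\Omega=(\operatorname{div}\hat\omega,v\circ\Phi)_{\hat\Omega}.$$
Take $v\circ\Phi=\operatorname{div}\hat\omega$.

(2) Given $v\in U_p$, solve $\operatorname{div}\hat\zeta=v\circ\Phi$ with $\hat\zeta=0$ on $\hat\Gamma_N$ and $\|\hat\zeta\|_1\lesssim\|v\|$. Apply (10) with $t=1$, and then Lemma 7. The resulting $\tau$ satisfies $(\operatorname{div}\tau,v)=\|v\circ\Phi\|^2$ and $\|\tau\|_{H(\operatorname{div})}\lesssim\|v\|$.

(3) Unique solvability follows from (2) and the positivity of $\mathcal A$. Apply (10) to $\hat\sigma$ to get $\omega$, and Lemma 7 to get $\tau$. Since $\sigma$ is symmetric, $\|\omega-\omega^T\|\le2\|\sigma-\omega\|$. Hence
$$\|\sigma-\tau\|\lesssim\|\sigma-\omega\|.\tag{11}$$

By (1), $\chi=\sigma_h-\tau$ is divergence-free, so $(\mathcal A(\sigma-\sigma_h),\chi)=0$. With $\operatorname{dev}$ denoting the trace-free part, it follows that
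$$\|\operatorname{dev}\chi\|^2\le2\mu(\mathcal A\chi,\chi)\le2\mu(\mathcal A(\sigma-\tau),\sigma-\tau)\le\|\sigma-\tau\|^2.$$

If $\Gamma_N\ne\emptyset$, choose $w$ vanishing on $\Gamma_D$ with $\operatorname{div}w=\operatorname{tr}\chi$ and $\|w\|_1\lesssim\|\operatorname{tr}\chi\|$. The identity
$$0=(\chi,\nabla w)=(\operatorname{dev}\chi,\nabla w)+\tfrac13(\operatorname{tr}\chi,\operatorname{div}w)$$
gives $\|\operatorname{tr}\chi\|\lesssim\|\operatorname{dev}\chi\|$.

If $\Gamma_N=\emptyset$, the same argument bounds $\operatorname{tr}\chi$ minus its mean. Testing with $I$ gives $\int\operatorname{tr}\chi=\int\operatorname{tr}(\sigma-\tau)$, which bounds the mean.

In both cases $\|\chi\|\lesssim\|\sigma-\tau\|$. Now (10) and (11) give the estimate. ∎

Theorem E measures the error on the meshed domain $\Omega$. If $\Omega$ only approximates a physical domain, there is an additional geometric error, which is not estimated here.
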